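\documentclass[english]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage{float}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{cite}

\floatstyle{ruled}
\newfloat{algorithm}{tbp}{loa}
\floatname{algorithm}{Algorithm}

\newtheorem{definitn}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remrk}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CS}{\mathrm{CS}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\LWE}{\mathrm{LWE}}

\begin{document}

\title{The Price of Tractable Reconstruction\\ in Compressive Sensing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Exhaustive search recovers a $K$-sparse signal of length $N$ from $O(K)$ Gaussian measurements, even under inverse-polynomial noise. Linear programming (LP) and subspace pursuit use on the order of $K\log(N/K)$ measurements. We give two reductions that account for this gap. The first assumes only the hardness of learning with errors, which follows from the worst-case hardness of lattice problems. It shows that no polynomial-time algorithm finds even a small constant fraction of the support from $(2-\epsilon)K\log(N/K)/\log K$ such measurements. For polylogarithmic $K$, where the subexponential form of the assumption is used, this bound is optimal up to a factor $O(\log\log N)$. The second reduction starts from a coarse hardness conjecture for sparse principal component analysis with a negative spike, and yields exact constants. For $K=N^{a}$, a polynomial-time algorithm needs $(2-o(1))K\log(N/K)$ measurements to recover a random zero-one signal, and $(2e-o(1))K\log(N/K)$ to recover all signals. These are the weak and strong thresholds of LP.
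\end{abstract}

\begin{IEEEkeywords}
Average-case complexity, compressive sensing, learning with errors, phase transitions, sparse signal reconstruction.
\end{IEEEkeywords}

\section{Introduction}

In compressive sensing, a signal $x\in\R^{N}$ with $K$ nonzero entries is to be reconstructed from
\[
y=\Phi x+e,
\]
where $\Phi$ is an $m\times N$ sampling matrix and $e$ is a small perturbation. The standard choice of $\Phi$, in theory and in simulations, has independent Gaussian entries.

For this choice, a search over all supports succeeds with $m=O(K)$. Every known efficient and noise-tolerant method needs more. Linear programming (LP) \cite{CT,Don} works with $m=O(K\log(N/K))$, and its exact thresholds were found by Donoho and Tanner \cite{DT}. The subspace pursuit (SP) algorithm of Dai and Milenkovic \cite{DM} and the CoSaMP algorithm \cite{NT} reach the same order at a much lower cost. Since then, the basic question has been whether the logarithmic factor reflects a weakness of these methods or a limit of efficient computation.

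The usual explanation is that $l_{0}$ minimization is NP-hard \cite{Nat}. That result, like later worst-case bounds \cite{ZWJ}, concerns specially built matrices. For Gaussian matrices, Gamarnik and Zadik \cite{GZ} conjectured that the gap is real and supported the conjecture by an overlap gap property. Bandeira et al.\ \cite{FP} proved lower bounds for tests based on low-degree polynomials. Both results apply to restricted classes of algorithms.

Reductions apply to all algorithms, but the known ones address other models. Gupte, Vafa and Vaikuntanathan \cite{GVV24} derived hardness of sparse regression from lattice problems in two cases: ill-conditioned Gaussian designs, and essentially isotropic designs in the regime where many signals fit the data. The reductions in \cite{KKMR,BDT} produce correlated designs, and those in \cite{BB} treat mixtures and corrupted samples. We know of no earlier reduction from a standard assumption to the basic case, in which $\Phi$ has i.i.d.\ Gaussian entries and $y$ determines $x$.

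The main contribution of this paper is such a reduction. Assume that the learning with errors (LWE) problem \cite{Reg} is hard. We prove that if
\begin{equation}
m\le(2-\epsilon)\frac{K\log(N/K)}{\log K},\label{eq:main}
\end{equation}
then no polynomial-time algorithm finds any fixed fraction of the support of a random zero-one signal. This holds at every inverse-polynomial noise level. The ratio of (\ref{eq:main}) to $K$ is unbounded, so no efficient noise-tolerant decoder works from $O(K)$ Gaussian measurements. For $K$ polylogarithmic in $N$, the bound shows that LP and SP are optimal up to a factor $O(\log\log N)$.

The idea comes from the ``lossy'' arguments of cryptography \cite{GKPV,MP,DMQ}. We construct matrices that cannot be told apart from Gaussian ones, but whose columns lie close to a hidden lattice. For these matrices each measurement carries only about $\frac12\log_{2}K$ bits, although the noise is tiny, so the signal cannot be recovered at all. A successful decoder would therefore distinguish the two kinds of matrices. The passage from uniform to Gaussian samples follows the work on continuous LWE \cite{BRST,GVV22}.

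The bound (\ref{eq:main}) is a factor $\log K$ below the LP threshold, and we do not remove this factor under LWE. Our second result removes it under a different assumption, a conjecture about sparse principal component analysis (PCA) with a negative spike. The conjecture involves no sharp constants, and it is used a polynomial factor below the reach of known algorithms. Even so, it implies that both Donoho--Tanner constants, $2$ for typical signals and $2e$ for all signals, are optimal among polynomial-time decoders.

Both results concern decoders that tolerate inverse-polynomial noise, as LP and SP do. For the signals we use, some noise is necessary: lattice basis reduction recovers zero-one signals from exact measurements \cite{ZG}.

Section~\ref{sec:prelim} defines the model and the assumptions. Section~\ref{sec:alg} describes the reduction from LWE, and Section~\ref{sec:lwe} analyzes it. Section~\ref{sec:sharp} derives the sharp thresholds, and Section~\ref{sec:concl} concludes. The technical proofs are collected in the Appendix.

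\section{\label{sec:prelim}Preliminaries}

\subsection{The Reconstruction Problem}

Logarithms are natural, $\|\cdot\|$ is the Euclidean norm, $^{*}$ denotes transposition, and $\one_{T}$ is the indicator vector of a set $T$. We write
\[
L:=\log(N/K).
\]
The $\cN(0,\sigma^{2})$ density is $\varphi_{\sigma}$, and $\varphi=\varphi_{1}$. A matrix is \emph{Gaussian} if its entries are i.i.d.\ $\cN(0,1)$. A quantity is \emph{negligible} if it is $N^{-\omega(1)}$.

Algorithms are randomized and may receive polynomially many bits of advice that depend only on the problem sizes. As is customary in average-case reductions, we describe sampling and arithmetic over the reals, with the understanding that they are carried out to polynomially many bits.

\begin{definitn}[Random instance]
In the problem $\CS(N,K,m,\eta)$, the matrix $\Phi\in\R^{m\times N}$ is Gaussian, $T$ is a uniform $K$-subset of $\{1,\dots,N\}$, and $w\sim\cN(0,I_{m})$, all independently. The decoder receives $\Phi$ and
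\[
y=\Phi x+\eta w,\qquad x=\one_{T},
\]
and returns a $K$-subset $\hat{T}$.
\end{definitn}

\begin{definitn}[Uniform decoder]
Let $\mathcal{X}$ be the set of vectors in $\{0,\pm1\}^{N}$ with $K$ nonzero entries. A decoder is \emph{uniform with tolerance $\eta$} if there is a set $\mathcal{G}$ of matrices, of Gaussian probability $1-o(1)$, with the following property. For all $\Phi\in\mathcal{G}$, $x\in\mathcal{X}$ and $y$ with $\|y-\Phi x\|\le\eta$, the decoder returns $x$ with probability at least $1/2$.
\end{definitn}

Without a bound on the running time, both tasks need few measurements.

\begin{lemma}[Exhaustive search]
\label{lem:search}$ $
\begin{enumerate}
\item Let $4K\le m\le N$. With probability at least $1-N^{-2K}$ over a Gaussian $\Phi$, the best $K$-sparse least-squares fit $\hat{x}$ to $\Phi x+e$ satisfies $\|\hat{x}-x\|\le2N^{3}\|e\|$ for all $K$-sparse $x$ and all $e$.
\item In $\CS(N,K,m,\eta)$, the best zero-one fit with $K$ ones equals $x$ except with probability $\binom{N}{K}(5\eta)^{m}+e^{-m/2}$.
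\end{enumerate}
\end{lemma}

The proof is given in Appendix~\ref{app:search}.

\begin{remrk}[The thresholds of LP]
\label{rem:LP}Let $K=\lfloor N^{a}\rfloor$ with $0<a<1$. With high probability, $l_{1}$ minimization stably recovers a fixed signal from $(2+\epsilon)KL$ measurements \cite{DT,CRPW}. It recovers all $K$-sparse signals from $(2e+\epsilon)KL$ exact measurements \cite{DT}.

The second statement survives inverse-polynomial noise. Apply it with sparsity $K+1$ to a Gaussian matrix $[\Phi,\Phi']$ with $2N$ columns. With high probability, every $\Phi v$ equals $-\Phi'v'$ for some $v'$ with $\|v'\|_{1}\le\sqrt{N}\|\Phi v\|$. The null space property of $[\Phi,\Phi']$ then gives, for $|T|=K$,
\[
\|v_{T}\|_{1}+2\|v_{T^{c}}\|_{\infty}\le\|v_{T^{c}}\|_{1}+\sqrt{N}\|\Phi v\|.
\]
The error $v$ of $l_{1}$ minimization satisfies $\|v_{T^{c}}\|_{1}\le\|v_{T}\|_{1}$, and hence $\|v\|_{1}\le2N^{3/2}\|\Phi v\|$.
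\end{remrk}

\subsection{The Hardness Assumptions}

\begin{definitn}[Learning with errors]
In the problem $\LWE(n,q,\alpha)$ with $m$ samples, one is given a uniform matrix $B\in\Z_{q}^{m\times n}$ and a vector $u\in[0,1)^{m}$. The vector is either \emph{uniform} and independent of $B$, or \emph{structured}:
\[
u=Bs/q+e\pmod 1,
\]
with $s$ uniform in $\Z_{q}^{n}$ and $e\sim\cN(0,\frac{\alpha^{2}}{2\pi}I_{m})$. The \emph{advantage} of a test is the difference between its acceptance probabilities in the two cases.
\end{definitn}

\begin{assumption}[LWE]
\label{ass:LWE}Let $q$ be prime, $0<\alpha<1$ and $\alpha q>2\sqrt{n}$.
\begin{enumerate}
\item \emph{(Polynomial form)} For every $c$ and $q\le n^{c}$, no test running in time $n^{c}$ has advantage $n^{-c}$ for infinitely many $n$.
\item \emph{(Subexponential form)} For some $\kappa\in(0,1)$, the same holds with $2^{n^{\k\appa}}$ in place of $n^{c}$.
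\end{enumerate}
\end{assumption}

Both forms are standard. A polynomial-time test with inverse-polynomial advantage gives a polynomial-time quantum algorithm that approximates the length of a shortest vector in \emph{every} $n$-dimensional lattice within a factor $\tilde{O}(n/\alpha)$ \cite{Reg,PRS}.

The next problem is needed only in Section~\ref{sec:sharp}.

\begin{definitn}[Negative spike]
In the problem $\NS(n,k,m,\tau)$, the set $S$ is a uniform $k$-subset of $\{1,\dots,n\}$ and $v=\one_{S}/\sqrt{k}$. One is given a matrix with $m$ independent rows drawn from $\cN(0,I_{n}-(1-\tau^{2})vv^{*})$, and must find $S$.
\end{definitn}

One can decrease $m$ by discarding rows, and increase $\tau$ by mixing the matrix with an independent Gaussian matrix.

\begin{assumption}[Negative spike, exponent $b>1$]
\label{ass:NS}For every $c$ and every sequence $k=k(n)$ with $n=k^{b+o(1)}$, no polynomial-time algorithm solves $\NS(n,k,\lceil k\log^{2}k\rceil,n^{-c})$ with probability $n^{-c}$ for infinitely many $n$.
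\end{assumption}

\begin{remrk}
For a spike of bounded strength, the known efficient algorithms for sparse PCA need roughly $\min(k^{2},n)$ samples \cite{DKWB}. This is polynomially more than Assumption~\ref{ass:NS} provides. Negative spikes have served as a source of hardness in \cite{BB,KKMR,BDT}, and \cite{KKMR} gives low-degree evidence for small $\tau$. Our version asks for recovery and has a nonnegative spike. We know of no reduction to it from LWE or from planted clique, and it is less established than Assumption~\ref{ass:LWE}.
\end{remrk}

\section{\label{sec:alg}The Reduction from LWE}

The reduction turns vectors on the torus into the columns of a sampling matrix, and then tests the decoder on a signal of its own choice. Put $\sigma=\sqrt{\log K}$ and $\beta=K^{-10}$, and let
\[
f(u)=\sum_{z\in\Z}\varphi_{\sigma}(u+z)=1+2\sum_{j\ge1}e^{-2\pi^{2}\sigma^{2}j^{2}}\cos2\pi ju.
\]
The second expression comes from Poisson summation. It shows that $|f-1|\le\beta$ for large $K$.

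\begin{algorithm}[H]
Input: $u_{1},\dots,u_{4N}\in[0,1)^{m}$, a decoder, and $\delta>0$.

\noindent Lifting:
\begin{enumerate}
\item Keep each $u_{j}$ independently with probability $\prod_{i=1}^{m}\frac{f(u_{ij})}{1+\beta}$. Reject if fewer than $N$ vectors are kept. Otherwise relabel the first $N$ of them $u_{1},\dots,u_{N}$.
\item Independently for all $i,j$, draw $G_{ij}\in u_{ij}+\Z$, giving the point $g$ probability $\varphi_{\sigma}(g)/f(u_{ij})$. Set $\Phi=G/\sigma$.
\end{enumerate}
\noindent Testing:
\begin{enumerate}
\item Draw $T$ and $w$, and set $y=\Phi\one_{T}+\eta w$.
\item Run the decoder on $(\Phi,y)$ to obtain $\hat{T}$.
\end{enumerate}
Output: Accept if and only if $|\hat{T}\cap T|\ge\delta K$.
\caption{\label{alg:lift}Lift and Test}
\end{algorithm}

\begin{lemma}[Properties of the lifting]
\label{lem:lift}Let $K$ be large and $2\le m\le K^{2}$.
\begin{enumerate}
\item \emph{(Uniform inputs)} If the inputs are independent and uniform, the lifting rejects with probability at most $e^{-N/2}$. Given that it does not reject, $\Phi$ is exactly Gaussian.
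\item \emph{(Size)} Given any kept vectors, every $K$-set $T$ satisfies
\[
\Pr\left[\|G\one_{T}\|^{2}>8\sigma^{2}Km\right]\le e^{-m}.
\]
\item \emph{(Anticoncentration)} Given any kept vectors, all $K$-sets $T,T'$ with $|T\setminus T'|=d\ge1$ and all $z\in\R^{m}$ satisfy
\[
\Pr\left[G(\one_{T}-\one_{T'})=z\right]\le(C/\sqrt{d})^{m},
\]
where $C$ is an absolute constant.
\end{enumerate}
\end{lemma}

The proof is given in Appendix~\ref{app:lift}.

\section{\label{sec:lwe}Lower Bounds from Lattice Problems}

The following theorem is unconditional, and applies to decoders of any running time.

\begin{thm}
\label{thm:main}For all $\epsilon,\delta\in(0,1)$ there are constants $c_{0}>0$ and $K_{0}$ with the following property. Let
\[
K\ge\max(K_{0},\log N),\quad N/K\ge K_{0},\quad e^{-\sqrt{K}}\le\eta\le\tfrac12,
\]
and let $m$ satisfy (\ref{eq:main}). Put $\alpha=\eta^{2}/K^{4}$, let $q$ be a prime in $(2K/\alpha,4K/\alpha]$, and let
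\[
n=\lfloor c_{0}KL/\log q\rfloor.
\]
Suppose that a decoder for $\CS(N,K,m,\eta)$ achieves $|\hat{T}\cap T|\ge\delta K$ with probability at least $\eta$. Then there is a test for $\LWE(n,q,\alpha)$ with at most $K^{2}$ samples and advantage at least $\eta/(8N)$. The test calls the decoder once, and otherwise runs in time polynomial in $N$.
\end{thm}

\begin{cor}
\label{cor:main}Fix $\epsilon,\delta\in(0,1)$ and $c>0$, and let $m$ satisfy (\ref{eq:main}). In each of the following cases, every polynomial-time decoder for $\CS(N,K,m,N^{-c})$ has
\[
\Pr\left[|\hat{T}\cap T|\ge\delta K\right]<N^{-c}
\]
for all large $N$.
\begin{enumerate}
\item The polynomial form of Assumption~\ref{ass:LWE} holds, and $K=\lfloor N^{a}\rfloor$ with $0<a<1$.
\item The subexponential form holds, $K\ge(\log N)^{1+2/\kappa}$, and $K=o(N)$.
\end{enumerate}
\end{cor}

\begin{IEEEproof}
Apply Theorem~\ref{thm:main} with $\eta=N^{-c}$. We have $\alpha q>2K\ge2\sqrt{n}$. The modulus, the running time and the inverse of the advantage are all $N^{O(1)}$. In the first case $n=\Theta(K)$, so that $N^{O(1)}=n^{O(1)}$. In the second case $n\ge K/\log N\ge(\log N)^{2/\kappa}$, so that $N^{O(1)}\le2^{n^{\kappa}}$.
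\end{IEEEproof}

\begin{remrk}
The hard instances do determine the signal. By the second part of Lemma~\ref{lem:search}, about $K/c$ measurements identify $T$ at noise level $N^{-c}$. For large $c$ this is far below (\ref{eq:main}). When $K=N^{o(1)}$, the bound (\ref{eq:main}) exceeds by an unbounded factor even the $4K$ measurements that identify all real $K$-sparse signals.
\end{remrk}

Theorem~\ref{thm:main} rests on the next statement, which involves no computational restriction.

\begin{thm}
\label{thm:lossy}Take the parameters of Theorem~\ref{thm:main}, with $m=\lfloor(2-\epsilon)KL/\log K\rfloor$. Let the inputs of Algorithm~\ref{alg:lift} be structured,
\[
u_{j}=Bs_{j}/q+e_{j}\pmod 1,
\]
with a common $B$ and independent pairs $(s_{j},e_{j})$. Then, for every decoder, the algorithm accepts with probability at most $\eta/4$.
\end{thm}

The proof is postponed to Appendix~\ref{app:lossy}.

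\subsection{Why Does a Structured Matrix Lose the Signal?}

After removal of the small errors $e_{j}$, the columns of $G$ lie in the lattice
\[
\mathcal{L}=\{Bs/q:\,s\in\Z^{n}\}+\Z^{m}.
\]
So does every sum of $K$ columns. The accumulated error is far smaller than the measurement noise, which masks it. In effect, $y$ reveals only one point of $\mathcal{L}$.

This point has coordinates of size about $\sigma\sqrt{K}$, and $\mathcal{L}$ consists of at most $q^{n}$ cosets of $\Z^{m}$. The point therefore takes about $q^{n}K^{m/2}$ values. There are at least $e^{KL}$ supports. Under (\ref{eq:main}), exponentially many of them share each typical value. The anticoncentration bound shows that most of these supports are nearly disjoint from one another, so no estimate can overlap many of them.

\subsection{Proof of Theorem \ref{thm:main}}

A decoder may ignore rows, so we may take $m=\lfloor(2-\epsilon)KL/\log K\rfloor$. Since $L\le K$, we have $K/\log K\le m\le K^{2}$.

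On uniform inputs, Algorithm~\ref{alg:lift} accepts with probability at least $(1-e^{-N/2})\eta\ge3\eta/4$, by Lemma~\ref{lem:lift}. On structured inputs it accepts with probability at most $\eta/4$, by Theorem~\ref{thm:lossy}.

Given an LWE instance $(B,u)$, choose $j$ uniformly from $\{1,\dots,4N\}$. Generate $j-1$ structured vectors with the matrix $B$, place $u$ in position $j$, fill the remaining positions with uniform vectors, and run Algorithm~\ref{alg:lift}. The differences of the acceptance probabilities telescope over $j$. The advantage is therefore at least $(\eta/2)/(4N)$, as claimed.

\section{\label{sec:sharp}Sharp Thresholds from Sparse PCA}

Throughout this section, $a\in(0,1)$ and $b\in(1,1/a)$ are fixed, and
\[
K=\lfloor N^{a}\rfloor,\qquad L_{b}:=\log(N/K^{b}).
\]

\begin{thm}[Optimality of the LP thresholds]
\label{thm:sharp}Let Assumption~\ref{ass:NS} hold with exponent $b$. Fix $\epsilon\in(0,1)$ and $c>0$.
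\begin{enumerate}
\item If $m\le(2-\epsilon)KL_{b}$, then every polynomial-time decoder for $\CS(N,K,m,N^{-c})$ has $\Pr[\hat{T}=T]\to0$.
\item If $m\le(2e-\epsilon)KL_{b}$, then no polynomial-time decoder is uniform with tolerance $N^{-c}$.
\end{enumerate}
If the assumption holds for every $b>1$, then both statements hold with $L$ in place of $L_{b}$.
\end{thm}

The last sentence follows from the others, because $L_{b}/L\to(1-ab)/(1-a)$, which tends to $1$ as $b\downarrow1$. By Remark~\ref{rem:LP}, the constants $2$ and $2e$ cannot be increased. If the assumption is granted for only one exponent $b$, however large, the theorem still gives the order $K\log N$ for all $a<1/b$, and the exact constants as $a\to0$.

Both parts are derived from the hardness of an intermediate problem. For $\mu\ge0$, let $Q(\mu,\tau)$ be the following law of a set $T$ and an $m\times N$ matrix $\Psi$. The last $m-1$ rows form an instance of $\NS(N,K,m-1,\tau)$ with support $T$. Given $T$, the first row is independent of them and has law $\cN(\mu\one_{T},I_{N})$.

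\begin{thm}[A shifted row does not help]
\label{thm:shift}Let Assumption~\ref{ass:NS} hold with exponent $b$. Let $m=\Theta(K\log N)$, $N^{-O(1)}\le\tau\le1/2$, and $\mu^{2}\le(2-\epsilon)L_{b}$ for a fixed $\epsilon>0$. Then under $Q(\mu,\tau)$, every polynomial-time algorithm finds $T$ from $\Psi$ with negligible probability.
\end{thm}

The proof is given in Appendix~\ref{app:shift}. The reduction does not know the planted columns, so it shifts \emph{all} columns of its input. It then adds enough decoy columns to make the shifted values look like the upper tail of a Gaussian sample. There is room for this when $K^{b}e^{\mu^{2}/2}\ll N$, which is the origin of the sharp constants.

In the two proofs below we again take $m$ as large as the theorem allows.

\subsection{Recovery of a Random Signal}

Put $\eta=N^{-c}$, $v=\one_{T}/\sqrt{K}$, $\theta=K/(K+\eta^{2})$ and $\tau^{2}=1-\theta$. In $\CS(N,K,m,\eta)$, the vector $y$ is independent of $T$. It can be written as
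\begin{equation}
y=\sqrt{K+\eta^{2}}\;\chi\,O_{1},\label{eq:y}
\end{equation}
where $O_{1}$ is the first column of a uniform orthogonal matrix $O$, and $\chi^{2}$ is an independent chi-square variable with $m$ degrees of freedom.

Given $(T,y)$, the rows of $\Phi$ are independent Gaussian vectors. Row $i$ has mean $y_{i}\one_{T}/(K+\eta^{2})$ and covariance $I-\theta vv^{*}$. Hence, given $(T,\chi,O)$, the rows of $\Psi=O^{*}\Phi$ are independent and have this same covariance. The first has mean $\sqrt{\theta}\chi v$, and the others have mean zero.

Let $\mu=\sqrt{\theta m/K}$, so that $\mu^{2}\le(2-\epsilon)L_{b}$. The conditional law of $\Psi$ just described differs from its law under $Q(\mu,\tau)$ only in the component $\xi$ of the first row along $v$. This component is $\cN(\sqrt{\theta}\chi,\tau^{2})$ here, and $\cN(\sqrt{\theta m},1)$ under $Q(\mu,\tau)$. On the event $|\xi-\sqrt{\theta m}|\le A$, the ratio of the first density to the second is at most $\tau^{-1}e^{A^{2}/2}$. Moreover,
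\[
\E(\chi-\sqrt{m})^{2}\le\E(\chi^{2}-m)^{2}/m=2,
\]
so in the sensing model this event fails with probability at most $3/A^{2}$.

Suppose that a decoder succeeds with probability at least a constant $p>0$ for infinitely many $N$. Choose $A^{2}=6/p$. Given $\Psi$ drawn from $Q(\mu,\tau)$, draw $\chi$ and $O$, and run the decoder on $\Phi=O\Psi$ and the vector (\ref{eq:y}). It returns $T$ with probability at least $\frac{p}{2}\tau e^{-A^{2}/2}$. This contradicts Theorem~\ref{thm:shift} and proves the first part of Theorem~\ref{thm:sharp}.

\subsection{Recovery of All Signals}

A uniform decoder must also handle those signals whose energy is contracted by $\Phi$. We plant a signal with $\|\Phi x\|^{2}\approx Km/e$, which lowers $\mu^{2}$ by the factor $e$. The next lemma shows that Gaussian matrices contain enough such signals for the planted one to go unnoticed. For $u\in\R^{m}$, let
\[
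\Lambda(u)=e^{m/2}e^{-(e-1)\|u\|^{2}/2}\,\one\{\|u\|^{2}\ge m/e\}.
\]
Apart from the indicator, this is the density of $\cN(0,I/e)$ relative to $\cN(0,I)$.

\begin{lemma}
\label{lem:second}Let $m\le(2e-\epsilon)KL$ and let $\Phi$ be Gaussian. Then
\[
W(\Phi):=\frac{1}{|\mathcal{X}|}\sum_{x\in\mathcal{X}}\Lambda\left(\Phi x/\sqrt{K}\right)
\]
satisfies $\E W^{2}\le4$ for all large $N$.
\end{lemma}

The proof is given in Appendix~\ref{app:second}.

Suppose that a polynomial-time decoder is uniform with tolerance $\eta=N^{-c}$, and let $\mathcal{G}$ be its set of matrices. Put $\mu=\sqrt{m/(eK)}$ and $\tau=\eta/N^{2}$, so that $\mu^{2}\le(2-\epsilon/e)L_{b}$. Given $\Psi$ drawn from $Q(\mu,\tau)$, form
\[
\Phi=O\Psi D,
\]
where $O$ is a uniform orthogonal matrix and $D$ is a diagonal matrix of random signs. The vector $x=D\one_{T}$ is uniform in $\mathcal{X}$, and
\[
u:=\Phi x/\sqrt{K}=O\begin{bmatrix}\xi\\ \tau g\end{bmatrix},
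\]
with independent $\xi\sim\cN(\sqrt{m/e},1)$ and $g\sim\cN(0,I_{m-1})$. Given $x$, the restriction of $\Phi$ to $x^{\perp}$ is Gaussian and independent of $(O,\xi,g)$.

Consider the event
\[
\mathcal{E}=\left\{0\le\xi-\sqrt{m/e}\le\tfrac12,\;\|g\|\le\sqrt{N}\right\},
\]
whose probability is bounded below by a positive constant. Restricted to $\mathcal{E}$, the law of $u$ is spherically symmetric. Its squared norm lies in $[m/e,\,m/e+\sqrt{m}]$ and has density $O(m^{-1/2})$. On the same interval, the squared norm of an $\cN(0,I/e)$ vector has density $\Omega(m^{-1/2})$, by Stirling's formula. The restricted law of $u$ thus has density $O(\Lambda)$ relative to $\cN(0,I)$.

Averaging over $x$, the restricted law of $\Phi$ has density $O(W)$ relative to a Gaussian matrix. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:second},
\[
\Pr[\mathcal{E},\;\Phi\notin\mathcal{G}]=o(1).
\]

Now choose $\xi'$ uniformly among the multiples of $\tau$ in $[0,N]$, and run the decoder on $\Phi$ and $y=\sqrt{K}\xi'O_{1}$. On $\mathcal{E}$, we have $|\xi'-\xi|\le\tau$ with probability at least $\tau/(2N)$. In that case
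\[
\|y-\Phi x\|\le\tau\sqrt{K(N+1)}\le\eta.
\]
The decoder therefore returns $x$, and with it $T$, with probability $\Omega(\tau/N)$. This contradicts Theorem~\ref{thm:shift} and completes the proof of Theorem~\ref{thm:sharp}.

\section{\label{sec:concl}Conclusion}

Under standard lattice assumptions, efficient noise-tolerant reconstruction from Gaussian measurements cannot improve on LP or SP by more than a factor of order $\log K$. Under the negative-spike assumption, it cannot improve on LP even in the leading constant. Two questions remain open: whether the factor $\log K$ can be removed under a worst-case assumption, and whether similar bounds hold for exact measurements of signals with generic real amplitudes.

\appendix
This appendix contains the proofs omitted from the main text.

\subsection{\label{app:search}Proof of Lemma \ref{lem:search}}

\begin{enumerate}
\item The distance from one column to the span of $2K-1$ others is the norm of a standard Gaussian vector of dimension at least $2K$. It is below $N^{-2}$ with probability at most $N^{-4K}$. There are at most $N^{2K}$ choices of columns. If none of these distances is below $N^{-2}$, then every $2K$-sparse $v$ satisfies $\|\Phi v\|\ge N^{-2}\|v\|_{\infty}\ge N^{-3}\|v\|$. Finally, $\|\Phi(\hat{x}-x)\|\le2\|e\|$.
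\item We have $\|w\|\le2\sqrt{m}$ except with probability $e^{-m/2}$. In that case, a competitor $x'$ that fits as well as $x$ has $\|\Phi(x-x')\|\le4\eta\sqrt{m}$. Now use $\|x-x'\|\ge\sqrt{2}$, the Chernoff bound $\Pr[\|g\|\le t\sqrt{m}]\le(\sqrt{e}\,t)^{m}$ for $g\sim\cN(0,I_{m})$, and a union bound.
\end{enumerate}

\subsection{\label{app:lift}Proof of Lemma \ref{lem:lift}}

Since $Km\le K^{3}$, we have $\left(\frac{1+\beta}{1-\beta}\right)^{Km}\le2$.
\begin{enumerate}
\item Each vector is kept with probability at least $1/2$, so Hoeffding's inequality bounds the rejection probability by $e^{-N/2}$. The kept vectors are independent with density $\prod_{i}f(u_{i})$. This is the law of $\cN(0,\sigma^{2}I)$ modulo $1$. The second step samples from the conditional law of such a Gaussian vector given its residue.
\item Completing the square gives, for real $t$,
\[
\E e^{tG_{ij}}=e^{\sigma^{2}t^{2}/2}\frac{f(u_{ij}-\sigma^{2}t)}{f(u_{ij})}.
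\]
Hence $z=G\one_{T}$ satisfies $\E e^{\langle t,z\rangle}\le2e^{K\sigma^{2}\|t\|^{2}/2}$ for all $t\in\R^{m}$. Averaging over $t\sim\cN(0,I/(2K\sigma^{2}))$ yields
\[
\E e^{\|z\|^{2}/(4K\sigma^{2})}\le2\cdot2^{m/2}.
\]
Markov's inequality now gives the bound $2^{1+m/2}e^{-2m}\le e^{-m}$.
\item Each coordinate of $G(\one_{T}-\one_{T'})$ is a sum of $2d$ independent variables. Each variable is supported on a translate of $\Z$, and has no atom of mass above $\varphi_{\sigma}(0)/(1-\beta)\le1/2$. By the Kolmogorov--Rogozin inequality \cite{Rog}, such a sum has no atom of mass above $C/\sqrt{d}$. The $m$ coordinates are independent.
\end{enumerate}

\subsection{\label{app:lossy}Proof of Theorem \ref{thm:lossy}}

Set
\[
r=\lceil2/\delta\rceil,\quad\delta'=2/r^{2},\quad c_{0}=\tfrac14\min(\epsilon/2,\delta').
\]
In this proof, $o(1)$ denotes a quantity that tends to zero as $K_{0}\to\infty$. Note that $K$, $L$ and $m\log(15\sigma)$ are all $o(KL)$, and that
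\begin{equation}
\tfrac{m}{2}\log K=(1-\epsilon/2-o(1))KL.\label{eq:budget}
\end{equation}
The argument has four steps: we remove the LWE errors, count all supports consistent with the measurements, count those close to $T$, and bound the success probability.

\emph{1) Removing the errors.} Some entry of some $e_{j}$ exceeds $\alpha\sqrt{K}$ in magnitude with probability at most $8Nme^{-\pi K}\le e^{-K}$. Here we used $N\le e^{K}$. Condition on inputs for which this does not happen, and on an outcome of the first lifting step that does not reject. Only $G$, $T$, $w$ and the coins of the decoder remain random.

Let $E$ be the matrix of errors of the $N$ kept vectors, and put $\bar{G}=G-E$. The columns of $\bar{G}$ lie in $\mathcal{L}$. For $x=\one_{T}$,
\[
\|Ex\|\le\sqrt{m}\,K\cdot\alpha\sqrt{K}\le\eta^{2}/K.
\]
Replace $y$ by $\bar{G}x/\sigma+\eta w$. Given $(G,T)$, this changes the law of $y$ by at most $\|Ex\|/(\sigma\eta)\le\eta/K$ in total variation. Let $p$ be the acceptance probability after the replacement.

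\emph{2) Many supports are consistent.} Let
\[
\mathcal{F}=\{T':\,|T'|=K,\;\bar{G}\one_{T'}=\bar{G}\one_{T}\}.
\]
By Lemma~\ref{lem:lift}, $\|\bar{G}x\|\le R:=3\sigma\sqrt{Km}$ except with probability $e^{-m}$. The number of points of a coset of $\Z^{m}$ in the ball of radius $R$ is at most the volume of the ball of radius $R+\sqrt{m}/2$. This volume is at most $(15\sigma\sqrt{K})^{m}$. So the ball of radius $R$ contains at most
\[
M:=q^{n}(15\sigma\sqrt{K})^{m}\le e^{(1-\epsilon/2+c_{0}+o(1))KL}
\]
points of $\mathcal{L}$. Put
\[
Z_{0}:=\frac{e^{-c_{0}KL}}{M}\binom{N}{K}\ge e^{(\epsilon/2-2c_{0}-o(1))KL}.
\]
For fixed $G$, at most $MZ_{0}$ supports are mapped to points of the ball that have fewer than $Z_{0}$ preimages. Since $T$ is uniform,
\begin{equation}
\Pr[|\mathcal{F}|<Z_{0}]\le e^{-m}+e^{-c_{0}KL}.\label{eq:fiber}
\end{equation}

\emph{3) Few of them are close to $T$.} Let $Z$ be the number of $T'\in\mathcal{F}$ with $|T\cap T'|\ge\delta'K$. The number of $K$-sets $T'$ with $|T\setminus T'|=d$ is at most $2^{K}(eN/d)^{d}\le e^{dL+2K}$. By the third part of Lemma~\ref{lem:lift},
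\[
\E Z\le1+e^{2K}C^{m}\sum_{1\le d\le(1-\delta')K}e^{dL-\frac{m}{2}\log d}.
\]
The last exponent is convex in $d$, so it is largest at an end of the range. At $d=1$ it is $o(KL)$. At $d=(1-\delta')K$ it is $(\epsilon/2-\delta'+o(1))KL$, by (\ref{eq:budget}). Since $\max(0,\epsilon/2-\delta')=\epsilon/2-4c_{0}$,
\[
\E Z\le e^{(\epsilon/2-4c_{0}+o(1))KL}\le e^{-c_{0}KL}Z_{0}.
\]
Let $T'$ be uniform in $\mathcal{F}$. Combining the last bound with (\ref{eq:fiber}) and $m=o(KL)$, we obtain
\begin{equation}
\Pr[|T\cap T'|\ge\delta'K]=\E\frac{Z}{|\mathcal{F}|}\le3e^{-m}.\label{eq:pair}
\end{equation}

\emph{4) The decoder fails.} Given $G$, $\bar{G}x$ and $\hat{T}$, the support $T$ is uniform in $\mathcal{F}$. Draw $T_{1},\dots,T_{r}$ independently and uniformly from $\mathcal{F}$. By Jensen's inequality, with probability at least $p^{r}$ each of them meets $\hat{T}$ in at least $\delta K$ points. On that event,
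\[
K\ge\Big|\bigcup_{i}(T_{i}\cap\hat{T})\Big|\ge2K-\sum_{i<j}|T_{i}\cap T_{j}|,
\]
so some pair has $|T_{i}\cap T_{j}|\ge\delta'K$. Every pair is distributed as $(T,T')$. Thus (\ref{eq:pair}) gives $p^{r}\le3r^{2}e^{-m}$.

The acceptance probability is therefore at most
\[
e^{-K}+\eta/K+(3r^{2}e^{-m})^{1/r}.
\]
Since $m\ge K/\log K$ and $\eta\ge e^{-\sqrt{K}}$, this is at most $\eta/4$ when $K_{0}$ is large.

\subsection{\label{app:shift}Proof of Theorem \ref{thm:shift}}

Call a random matrix \emph{$k$-planted} if it is generated as follows. First, $k$ columns with an arbitrary joint law are placed in uniformly random distinct positions. Then the other positions are filled with independent standard Gaussian columns. The next lemma attaches an extra row to such a matrix. It is in the spirit of the rejection kernels of \cite{BBH}.

\begin{lemma}[Decoys]
\label{lem:decoy}Let $\nu$ be an efficiently computable and samplable probability density with $\nu\le A\varphi$, where $A\ge2$, and let $n'\ge4An$. A $k$-planted matrix with $n$ columns can be transformed efficiently into one with $n'$ columns, together with an extra row. The planted columns are unchanged. Up to an error $e^{-n/2}$ in total variation, the entries of the extra row are independent given the new matrix and its planted positions. They have density $\nu$ in the planted positions and $\varphi$ elsewhere.
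\end{lemma}

\begin{IEEEproof}
Write $\varphi=\nu/A+(1-1/A)\nu'$, where $\nu'$ is a probability density. Draw a binomial variable $X$ with parameters $n'-k$ and $1/A$. Its mean is at least $3n$, so $X\ge n-k$ except with probability $e^{-n/2}$.

Append $n'-n$ fresh Gaussian columns. Label the $n$ original columns and $X-(n-k)$ of the fresh ones with independent samples from $\nu$. Label the rest with samples from $\nu'$. Finally, permute the labeled columns uniformly.

The planted columns receive labels from $\nu$. The other $n'-k$ columns are i.i.d.\ and independent of the labels. Exactly $X$ of them, in uniformly random positions, receive labels from $\nu$. Their labels are therefore i.i.d.\ with density $\varphi$.
\end{IEEEproof}

The lemma cannot be applied to $\cN(\mu,1)$ directly, because the upper tail of this law is too heavy. The reduction will generate the few planted columns in that tail by itself.

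Suppose that an algorithm finds $T$ with probability $p\ge N^{-O(1)}$ for infinitely many $N$. Let $n=\lceil K^{b}\rceil$.

\emph{1) Separating the tail.} Let $s=\gamma\sqrt{\log K}$, where the constant $\gamma\in(0,1)$ is so small that
\[
\mu^{2}/2+\mu s\le(1-\epsilon/4)L_{b}.
\]
Let $U$ be the set of $j\in T$ with $\Psi_{1j}>\mu+s$. Each $j\in T$ belongs to $U$ independently, with probability at most $K^{-\gamma^{2}/2}$. Hence $|U|\le2K^{1-\gamma^{2}/2}$ except with negligible probability. We can therefore fix $t\le2K^{1-\gamma^{2}/2}$ such that the algorithm succeeds with probability at least $p/2$ given $|U|=t$. Put $k=K-t$, so that $n=k^{b+o(1)}$.

Given $|U|=t$, the set $U$ is a uniform $t$-subset of $T$, and the last $m-1$ rows keep their law. The entries of the first row are independent. On $U$ they are $\cN(\mu,1)$ conditioned to exceed $\mu+s$. On $T\setminus U$ they are $\cN(\mu,1)$ conditioned not to exceed it, and we call this density $\nu$. Elsewhere they are standard. We have $\nu\le A\varphi$ with
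\[
A=2e^{\mu^{2}/2+\mu s}\le2(N/K^{b})^{1-\epsilon/4}.
\]

\emph{2) Reduction to a problem with hints.} Define the \emph{hinted problem} as $\NS(8n+t,K,m-1,\tau)$ with $t$ of the planted columns revealed. Its input is a matrix $H_{U}$ of $t$ revealed columns and a matrix $H$ of $8n$ further columns. Given $H_{U}$, the matrix $H$ is $k$-planted. The task is to find its planted set $S$.

For large $N$ we have $N-t\ge4A\cdot8n$. Apply Lemma~\ref{lem:decoy} to $H$, with the density $\nu$ and $n'=N-t$. Label the columns of $H_{U}$ with samples from the upper tail, and insert them in random positions. Up to a negligible error, the result has law $Q(\mu,\tau)$ given $|U|=t$. So the hinted problem can be solved with probability at least $p/3$. If $t=0$, this already contradicts Assumption~\ref{ass:NS}. Let $t\ge1$.

\emph{3) The law of $H$ given the hints.} Put $\theta=1-\tau^{2}$, $v=\one_{S}/\sqrt{k}$ and $h=H_{U}\one/\sqrt{t}$. Given $S$, the pairs $(h_{i},(Hv)_{i})$ are independent and centered Gaussian, with covariance
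\[
\begin{bmatrix}1-\theta t/K & -\theta\sqrt{tk}/K\\
-\theta\sqrt{tk}/K & 1-\theta k/K\end{bmatrix}.
\]
This matrix has determinant $\tau^{2}$. All remaining components of $[H_{U},H]$ are standard and independent of these pairs. Consequently, given $H_{U}$,
\[
Hv\sim\cN\Big(-\frac{\theta\sqrt{tk}}{K-\theta t}\,h,\;\tau_{0}^{2}I\Big),\qquad\tau_{0}^{2}=\frac{\tau^{2}K}{K-\theta t},
\]
and $\tau\le\tau_{0}<1$.

Let $O$ be an orthogonal matrix with first column $-h/\|h\|$. Given $H_{U}$, the last $m-2$ rows of $O^{*}H$ form an instance of $\NS(8n,k,m-2,\tau_{0})$. Given also $S$, the first row is independent of them and has law
\begin{equation}
\cN\left(\mu_{0}\one_{S},\,I-(1-\tau_{0}^{2})vv^{*}\right),\qquad\mu_{0}=\frac{\theta\sqrt{t}\,\|h\|}{K-\theta t}.\label{eq:row}
\end{equation}
Except with negligible probability, $\|h\|\le\sqrt{K}\log N$. In that case $\mu_{0}\le2\sqrt{t/K}\log N=N^{-\Omega(1)}$.

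\emph{4) Simulating the hints.} Let $\nu_{0}$ be the density of $\cN(\mu_{0},1)$ conditioned not to exceed $\mu_{0}+\log N$. By the bound on $\mu_{0}$, we have $\nu_{0}\le2\varphi$.

Under (\ref{eq:row}), all entries on $S$ are at most $\mu_{0}+\log N$, except with negligible probability. The density of (\ref{eq:row}) is everywhere at most $\tau_{0}^{-1}$ times that of $\cN(\mu_{0}\one_{S},I)$. On the event just described, it is therefore at most
\begin{equation}
\tau^{-1}\prod_{j\in S}\nu_{0}(g_{j})\prod_{j\notin S}\varphi(g_{j})\label{eq:dom}
\end{equation}
at the point $g$.

Now take an instance of $\NS(n,k,m-2,\tau_{0})$. Sample $H_{U}$ from its marginal law, which does not involve $S$, and compute $O$ and $\mu_{0}$. Apply Lemma~\ref{lem:decoy} with $\nu_{0}$, $A=2$ and $n'=8n$. Put the extra row on top, and multiply by $O$ to obtain $H$. By (\ref{eq:dom}), every event has probability at least $\tau$ times its probability in the hinted problem, up to a negligible error. We thus find the planted set with probability at least $\tau p/4$.

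Since $m\le k\log^{2}k$ for large $N$, and both $\tau_{0}$ and $\tau p$ are at least $n^{-O(1)}$, this contradicts Assumption~\ref{ass:NS}.

\subsection{\label{app:second}Proof of Lemma \ref{lem:second}}

Let $x,x'$ be independent and uniform in $\mathcal{X}$, and put $J=|\langle x,x'\rangle|$. Then $\E W^{2}=\E F(J/K)$, where
\[
F(\rho)=\E\,\Lambda(X)\Lambda(Y)
\]
for standard Gaussian vectors $X,Y\in\R^{m}$ with correlation $\rho$ in each coordinate.

\emph{1) Two bounds on $F$.} We claim that for $0\le\rho\le1$,
\begin{equation}
F(\rho)\le\min\left\{e^{m\rho^{2}/2},\;e^{m\rho/(2e)}\right\}.\label{eq:F}
\end{equation}
Let $\omega=e-1$ and $0\le t\le\omega$. The indicator in $\Lambda$ implies that
\[
\Lambda(u)\le e^{(1+t)m/(2e)}e^{-t\|u\|^{2}/2}.
\]
A Gaussian integral then gives
\begin{equation}
F(\rho)\le e^{(1+t)m/e}\left((1+t)^{2}-t^{2}\rho^{2}\right)^{-m/2}.\label{eq:Ft}
\end{equation}
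For $t=\omega$, the right side equals $(1-\omega^{2}\rho^{2}/e^{2})^{-m/2}$. Since $\omega^{2}/e^{2}<1/2$, the first bound in (\ref{eq:F}) follows.

For the second bound, put $z=1-\rho$ and $t=\omega(1+z)/2$. Then
\[
(1+t)^{2}-t^{2}\rho^{2}=e+\omega z+\tfrac{\omega^{2}}{4}z(2+3z-z^{3}).
\]
On $[0,1]$ we have $e^{z}\le1+z+(e-2)z^{2}$, and hence $e^{1+z}\le e+ez+(\omega^{2}-1)z^{2}$. The displayed quantity therefore exceeds $e^{1+z}$ by at least
\[
z\left[\left(\tfrac{\omega^{2}}{2}-1\right)+\left(1-\tfrac{\omega^{2}}{4}\right)z-\tfrac{\omega^{2}}{4}z^{3}\right].
\]
This is nonnegative, because the first two coefficients are positive and sum to $\omega^{2}/4$. Now (\ref{eq:Ft}) yields
\[
\frac{\log F(\rho)}{m}\le\frac{1+t}{e}-\frac{1+z}{2}=\frac{\rho}{2e}.
\]

\emph{2) Averaging over the overlap.} Put $\epsilon'=\epsilon/(2e)$. By (\ref{eq:F}),
\[
F(J/K)\le\min\left\{e^{eLJ^{2}/K},\;e^{(1-\epsilon')LJ}\right\}.
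\]
The number of common support positions of $x$ and $x'$ is hypergeometric. Comparison with the binomial law \cite{Hoe} gives, for $s\ge0$,
\begin{equation}
\E e^{sJ}\le2\exp\left(Ke^{-L}(\cosh s-1)\right).\label{eq:mgf}
\end{equation}

Let $j_{0}=K/(8e)$. Taking $s=L$ in (\ref{eq:mgf}), we see that the event $J>j_{0}$ contributes at most $2e^{K-\epsilon'Lj_{0}}=o(1)$ to $\E W^{2}$.

For $0\le j\le j_{0}$, take $s=4eLj/K\le L/2$. Since $\cosh s-1\le s^{2}e^{s}$, for large $N$ we have
\[
Ke^{-L}(\cosh s-1)\le sj\cdot4eLe^{-L/2}\le sj/2.
\]
Markov's inequality and (\ref{eq:mgf}) give $\Pr[J\ge j]\le2e^{-2eLj^{2}/K}$. Thus $V=(eLJ^{2}/K)\,\one\{J\le j_{0}\}$ satisfies $\Pr[V\ge\lambda]\le2e^{-2\lambda}$ for all $\lambda>0$, and $\E e^{V}\le3$. Altogether $\E W^{2}\le3+o(1)$, which proves the lemma.

\end{document}
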